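\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{main}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{mem}{Example}[section]
\newtheorem{defin}{Definition}[section]
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Emb}{\mathrm{Emb}}
\begin{document}
\title{\huge Family Blowups at a Node and Exotic Loops of Diffeomorphisms of the $K3$ Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper applies a nodal analogue of the family blowup construction of A.-K. Liu [Liu] to the map
$$\pi_1\Diff(X)\longrightarrow \pi_1\Homeo(X)$$
for a closed simply connected four-manifold $X$. A nonzero element of its kernel is called an exotic loop. We show that the kernel has infinite rank for the $K3$ surface, for many other irreducible complex surfaces, and for ${\bf CP}^2$ blown up at ten or more points. For spin manifolds we also find all the rational relations which the loops in question satisfy in the topological category, relative to a ball.

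The comparison of these two groups by gauge theory began with Ruberman's exotic diffeomorphisms [Ru]. Auckly and Ruberman [AR] later found infinitely many exotic loops, and exotic spheres of diffeomorphisms of each dimension. Their manifolds contain $S^2\times S^2$ summands, on which the construction depends. For irreducible manifolds, Baraglia and Konno found exotic diffeomorphisms of certain complex surfaces [BK2], and they showed that the map above is not surjective for $K3$ [BK1]. The classes of Watanabe [Wat] and Lin--Xie [LX] give further differences between $\Diff$ and $\Homeo$ in higher degrees.

Loops of infinite order on complex surfaces were constructed by Smirnov [Sm]. Baraglia [Ba] proved that $\pi_1\Diff(K3)$ has infinite rank, and Lin [Lin] extended this to a large class of manifolds, using loops supported near $(-2)$-spheres. Each of these generators is topologically nontrivial, as Pontryagin classes show. What happens to the groups they generate in $\pi_1\Homeo(X)$ was left open; see [Ko, Section 3.2] and the introduction of [AR], which also notes that their behavior under stabilization is unknown. To our knowledge no exotic loop was known on any simply connected irreducible closed four-manifold.

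Our result can be compared with the shape of the family blowup formula. It expresses a family invariant through two ingredients, the Chern class of an obstruction bundle and an ordinary Seiberg-Witten invariant. For a family over $S^2$ the first is a polynomial of degree three in the homology classes involved, while the second is far from polynomial. A fourth finite difference therefore removes the first ingredient and keeps the second. We prove that such a difference is trivial as a loop of homeomorphisms.

The paper is arranged as follows. Section \ref{section; node} constructs the loops as family blowups and computes their characteristic numbers. Section \ref{section; formula} uses the blowup formula to prove their smooth independence, and sub-section \ref{subsection; examples} lists examples. Section \ref{section; relation} proves the fourth difference relation, and its two sub-sections apply it to homeomorphisms and to stabilization. Section \ref{section; cubic} shows that these relations account for all rational topological relations. The last two sections use no gauge theory.

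\medskip

We first fix notation. All four-manifolds are oriented, $X$ is closed and simply connected, and we identify $H^2(X,{\bf Z})$ with $H_2(X,{\bf Z})$. A class of square $-2$ is a {\em root}. A class is {\em ordinary} if it is not characteristic. We fix a closed ball $D\subset X$ and write $\Homeo(X,D)$ for the group of homeomorphisms which are the identity on $D$. Fundamental groups of topological groups are written additively.

A $spin^c$ structure is specified by its first Chern class $c$, and
$$d(c)={c^2-2\chi(X)-3\sigma(X)\over 4}.$$
If $d(c)=0$ there is the Seiberg-Witten invariant $SW(c)$. If $d(c)=-2$, counting solutions on the bundle over $S^2$ clutched by a loop gives a homomorphism [LL]
$$FSW(\,\cdot\,,c):\pi_1\Diff(X)\longrightarrow {\bf Z}.$$
When $b^+_2\leq 3$ a chamber is needed. We use the constant one, given by a large perturbation in the direction of a fixed class of positive square. On a rational surface this class is a K\"ahler class.

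By a {\em hyperbolic configuration} in $X$ we mean a set of smoothly embedded $(-2)$-spheres whose intersection numbers are those of the tree $T_{2,3,7}$ or $T_{3,3,4}$, and one of which has simply connected complement. These trees are the affine diagrams $\tilde E_8$ and $\tilde E_6$ with one more vertex $G$, attached at a vertex of multiplicity one. Let $F$ be the null root of the affine diagram and let $\delta$ be the trivalent vertex. Then
\begin{equation}\label{eq; triple}
\delta^2=-2,\quad F^2=0,\quad F\cdot G=1,\quad G^2\in 2{\bf Z},\quad \delta\cdot F=\delta\cdot G=0.
\end{equation}
The class $\delta$ is ordinary, since it has odd intersection with a neighboring root. Reflections in $(-2)$-spheres are realized by diffeomorphisms. The Weyl group acts transitively on the real roots, and these include all $\delta+kF$ [Kac]. Hence each class $\delta+kF$, $k\in{\bf Z}$, is represented by a smooth sphere $S_k$ with simply connected complement. We choose $S_k$ disjoint from $D$.

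In section \ref{section; node} a loop $\tau(S)$ is attached to every oriented $(-2)$-sphere $S$. Our results are the following.

\begin{main}(Exotic loops)\label{main; exotic}
Let $X$ be a closed simply connected smooth four-manifold with a hyperbolic configuration. Assume either that $b^+_2>1$ and $SW(c)\neq 0$ for some $c$ with $d(c)=0$, or that $X={\bf CP}^2\sharp n\overline{{\bf CP}^2}$, $n\geq 10$, with the configuration of example \ref{mem; rational}. Then the loops
$$\gamma_k=\tau(S_k)-4\tau(S_{k+1})+6\tau(S_{k+2})-4\tau(S_{k+3})+\tau(S_{k+4}),\qquad k\in {\bf Z},$$
have the following properties.

\noindent (i). They are linearly independent in $\pi_1\Diff(X)$.

\noindent (ii). They vanish in $\pi_1\Homeo(X,D)$, and hence in $\pi_1\Homeo(X)$.

\noindent (iii). They vanish in $\pi_1\Diff(X\sharp 2(S^2\times S^2))$.

In particular the kernel of $\pi_1\Diff(X)\to\pi_1\Homeo(X)$ has infinite rank for the $K3$ surface, for every simply connected minimal elliptic surface with $p_g>0$, for every smooth surface of degree at least $4$ in ${\bf CP}^3$, and for ${\bf CP}^2\sharp n\overline{{\bf CP}^2}$ with $n\geq 10$.
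\end{main}

\begin{main}(The topological relations)\label{main; cubic}
Let $X$ be a closed simply connected spin four-manifold with $b^+_2,b^-_2\geq 3$. Let $\Sigma_1,\dots,\Sigma_r\subset X-D$ be oriented $(-2)$-spheres with simply connected complements, in the classes $\delta_1,\dots,\delta_r$. For integers $n_i$, the loop $\sum n_i\tau(\Sigma_i)$ has finite order in $\pi_1\Homeo(X,D)$ if and only if
$$\sum_i n_i\,(x\cdot\delta_i)^3=0\qquad\mbox{for all }x\in H_2(X,{\bf Z}).$$
For the $K3$ surface, the loops of all such smooth spheres generate a group of infinite rank in $\pi_1\Diff(X)$ and a group of rank $2024$ in $\pi_1\Homeo(X,D)$.
\end{main}

\section{The family blowing up construction at a node}\label{section; node}

The construction in [Liu] blows up a section of a fiber bundle with respect to a complex structure on its normal bundle. It produces a nontrivial family even from a constant section of a product, if the complex structure is allowed to vary. We apply this to the vertex of the cone ${\bf R}^4/\pm 1$. The resulting loops are those studied by Lin [Lin].

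View ${\bf R}^4$ as the quaternions, with $Sp(1)$ acting by left multiplication. The subgroup $U(1)=\{e^{it}\}$ makes ${\bf R}^4$ a complex vector space. Let $N$ be the blowup of $B^4/\pm 1$ at the vertex. It is the disc bundle of ${\cal O}(-2)$ over ${\bf CP}^1$, and $U(1)$ acts on it by rotating the fibers with weight two. Put
$${\cal N}=Sp(1)\times_{U(1)}N\longrightarrow Sp(1)/U(1)=S^2.$$
The base is the twistor sphere, and the fiber over a complex structure $J$ is the blowup of the vertex with respect to $J$. Since $Sp(1)$ acts on $\partial N={\bf RP}^3$, the boundary of ${\cal N}$ is identified with $S^2\times{\bf RP}^3$.

Thus ${\cal N}$ is clutched by a loop $\tau$ of diffeomorphisms of $N$ which are the identity near $\partial N$. Explicitly, $\tau$ is the $U(1)$ action, cut off in a collar of $\partial N$ by a contraction of the loop $U(1)$ in $Sp(1)$. Its class does not depend on the contraction, because $\pi_2Sp(1)=0$.

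\begin{defin}
Let $S$ be an oriented $(-2)$-sphere in a four-manifold. Identify a tubular neighborhood of $S$ with $N$, preserving the orientations of the manifold and of the sphere. The twist $\tau(S)$ is the extension of $\tau$ by the identity.
\end{defin}

Isotopic spheres have homotopic twists. Left multiplication by the quaternion $j$ induces an orientation preserving bundle map of $N$ which reverses the zero section. It normalizes $Sp(1)$ and inverts $U(1)$. Therefore
\begin{equation}\label{eq; odd}
\tau(-S)=-\tau(S).
\end{equation}

A loop $\gamma$ in $\Homeo(X,D)$ clutches a bundle ${\cal X}_\gamma\to S^2$ containing $S^2\times D$. Each $x\in H^2(X,{\bf Q})$ has a unique extension $\tilde x\in H^2({\cal X}_\gamma,{\bf Q})$ which vanishes on $S^2\times D$. Define the cubic form
$$C_\gamma(x)=\int_{{\cal X}_\gamma}\tilde x^3.$$
It depends additively on $\gamma$, as one sees by pinching the base to $S^2\vee S^2$.

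\begin{lemm}\label{lemm; cubic}
Let $S\subset X-D$ represent $\delta$. For a suitable universal orientation of the base,
$$C_{\tau(S)}(x)=(x\cdot\delta)^3.$$
If $S$ is smooth, the index bundle of the fiberwise Dirac operators of the $spin^c$ structure $\tilde c$ has degree $(m^3-4m)/48$, where $m=c\cdot\delta$.
\end{lemm}

\noindent Proof of lemma \ref{lemm; cubic}:
The exceptional locus of ${\cal N}$ is $Z=S^2\times{\bf CP}^1$, and its normal bundle has bidegree $(\pm 2,-2)$. Let $e$ be the class dual to $Z$, and orient the base so that $\int e^3=-8$. Along $Z$ the vertical tangent bundle is the sum of $T{\bf CP}^1$ and the normal bundle. Its first Pontryagin class thus satisfies $\int e\,p_1=\int e^3=-8$.

Write $x=x_0-{1\over 2}(x\cdot\delta)\delta$, so that $x_0\cdot\delta=0$. The rational class $x_0$ can be supported away from $N$ and $D$, where the bundle is a product. So $\tilde x=\tilde x_0-{1\over 2}(x\cdot\delta)e$, and $\tilde x_0$ contributes to neither of the numbers
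$$\int\tilde x^3=(x\cdot\delta)^3,\qquad \int\tilde x\,p_1=4(x\cdot\delta).$$
By the family index theorem the degree of the index bundle is ${1\over 48}\int(\tilde c^3-\tilde c\,p_1)$. $\Box$

\section{The Blowup Formula and the Smooth Independence of the Twists}\label{section; formula}

Recall how the family blowup formula of [Liu] arises. One stretches the neck around the exceptional locus. The cap is negative definite and has positive scalar curvature, so it carries a single reducible solution in each fiber. The cokernels of its Dirac operators form an obstruction bundle ${\bf W}$ over the base. The family invariant is the integral of the Euler class of ${\bf W}$, twisted by the tautological line bundle, over the moduli space of the blown down family.

In [Liu] the neck is $S^3$. Lin [Lin] proved the corresponding gluing formula when the neck is an $L$-space, and applied it to the family ${\cal N}$, whose neck is ${\bf RP}^3$. We quote the case in which ${\bf W}$ has rank one. It is the only gluing result used below.

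\begin{theo}(Blowup formula at a node, [Lin])\label{theo; node}
Let $b^+_2(X)\geq 1$, and let $S\subset X$ be a smooth $(-2)$-sphere in the class $\delta$. If $d(c)=0$ and $c\cdot\delta=0$, then
$$FSW(\tau(S),c+2\delta)=\pm\deg{\bf W}\cdot SW(c)=\pm SW(c).$$
\end{theo}

The value of the degree can be read from lemma \ref{lemm; cubic}. By excision, ${\bf W}$ is the difference of the index bundles for $c$ and for $c+2\delta$. These have $m=0$ and $m=-4$, so $\deg{\bf W}=1$.

\medskip

\noindent Proof of main theorem \ref{main; exotic}(i):
Put $\delta_k=\delta+kF$. We claim that there is a characteristic class $c_0$ with
\begin{equation}\label{eq; extremal}
\begin{gathered}
d(c_0)=0,\qquad c_0\cdot\delta=c_0\cdot F=0,\qquad SW(c_0)\neq 0,\\
SW(c_0-2iF)=0\quad\mbox{for all }i>0.
\end{gathered}
\end{equation}

Suppose first that $b^+_2>1$. The set of basic classes is finite and is preserved by the reflections $c\mapsto c+(c\cdot\delta_k)\delta_k$. The $\delta_k$ are pairwise non-proportional, so a basic class has $c\cdot\delta_k=0$ for all but finitely many $k$. Hence $c\cdot\delta=c\cdot F=0$. Start from a basic class $c$ with $d(c)=0$, and let $c_0=c-2iF$ with $i$ as large as possible among the basic classes of this form.

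In the rational case take $c_0=-K_X$. It is orthogonal to the configuration and has $d(c_0)=0$. By [T], $SW(-K_X)=\pm 1$, and $SW(-K_X+2A)=0$ whenever $A$ has negative area for a K\"ahler form. The class $F$ has positive area when the exceptional curves are small. This proves the claim.

Now apply theorem \ref{theo; node} to the sphere $S_l$ and the class $c=c_0+2(k-l)F$, which has $d(c)=0$ and $c\cdot\delta_l=0$. Since $c+2\delta_l=c_0+2\delta_k$, we obtain
$$FSW(\tau(S_l),c_0+2\delta_k)=\pm SW(c_0+2(k-l)F).$$
By (\ref{eq; extremal}) this is nonzero for $l=k$ and zero for $l>k$. Given a nontrivial finite combination of the $\tau(S_l)$, let $k$ be the least index which occurs. Then $FSW(\,\cdot\,,c_0+2\delta_k)$ does not vanish on the combination. So the $\tau(S_l)$ are linearly independent. The same holds for the $\gamma_k$, because multiplication by $(1-z)^4$ is injective on ${\bf Z}[z,z^{-1}]$. $\Box$

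\subsection{\bf Applications to Complex Surfaces}\label{subsection; examples}

We check that the manifolds named in main theorem \ref{main; exotic} satisfy its hypotheses.

\begin{mem}\label{mem; milnor}
Let $M(a,b,c)$ be the Milnor fiber of $x^a+y^b+z^c$. It embeds in $M(a',b',c')$ when $a\leq a'$, $b\leq b'$ and $c\leq c'$. By Gabrielov's diagrams [Ga], $M(2,3,7)$ contains vanishing spheres forming the tree $T_{2,3,7}$, and $M(3,3,4)$ contains vanishing spheres forming the tree $T_{3,3,4}$. All vanishing spheres of one singularity are equivalent under the geometric monodromy, and here some two of them meet transversely in a single point. So each has a transverse sphere, and its complement in a simply connected manifold is simply connected.

A simply connected minimal elliptic surface with $p_g>0$ is diffeomorphic to some $E(n)_{p,q}$ with $n\geq 2$. It contains $M(2,3,6n-1)$ as the complement of a nucleus [GS], and hence contains $M(2,3,7)$. A smooth surface of degree $d\geq 4$ in ${\bf CP}^3$ contains $M(d,d,d)$, and hence $M(3,3,4)$. All these surfaces have $b^+_2>1$ and $SW(-K_X)=\pm 1$. The $K3$ surface belongs to both lists.
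\end{mem}

\begin{mem}\label{mem; rational}
In ${\bf CP}^2\sharp n\overline{{\bf CP}^2}$, $n\geq 10$, the classes $H-E_1-E_2-E_3$ and $E_i-E_{i+1}$, $1\leq i\leq 9$, are represented by $(-2)$-spheres and form the tree $T_{2,3,7}$. The sphere in the class $E_1-E_2$ meets an exceptional sphere transversely once, so its complement is simply connected. Here $F=3H-E_1-\cdots-E_9$ and $G=E_9-E_{10}$.
\end{mem}

\section{The Fourth Difference Relation}\label{section; relation}

We now prove a smooth relation among twists, in a model manifold where $F$ is represented by spheres. The picture of spheres tubed to meridians of arcs is familiar from Wall's diffeomorphisms [Wall], from the barbells of Budney and Gabai [BG], and from Watanabe's Borromean families [Wat].

Choose four disjoint half-balls along $\partial N$, away from the zero section $S$. In the $i$-th half-ball choose an unknotted arc with endpoints on $\partial N$, and let $h_i\cong D^1\times D^3$ be its tubular neighborhood. For $I\subset\{1,2,3,4\}$ let $W_I$ be the closure of $N-\bigcup_{i\in I}h_i$. Then
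$$W=W_{\{1,2,3,4\}}\cong N\natural\, 4(S^2\times D^2),$$
and the cores $F_1,\dots,F_4$ of the four summands are meridian spheres of the arcs. Orient the $F_i$ and join them to $S$ by disjoint arcs. Let $S_I\subset W$ be the $(-2)$-sphere obtained by tubing $S$ to the $F_i$ with $i\in I$. We write $\Diff_\partial$ for the diffeomorphisms which are the identity near the boundary.

\begin{prop}\label{prop; four}
In $\pi_1\Diff_\partial(W)$,
$$\sum_{I\subset\{1,2,3,4\}}(-1)^{|I|}\,\tau(S_I)=0.$$
\end{prop}

The proof uses the multiple disjunction theorem of Goodwillie and Klein [GK]. Let $P,Q_1,\dots,Q_r$ be disjoint compact submanifolds of a compact $n$-manifold $Y$, $n\geq 4$, whose handle dimensions $p,q_1,\dots,q_r$ relative to $\partial Y$ are at most $n-3$. The theorem states that the $r$-cube
$$J\longmapsto \Emb_\partial\Bigl(P,\;Y-\bigcup_{j\in J}Q_j\Bigr)$$
is $\bigl(1-p+\sum_j(n-q_j-2)\bigr)$-cartesian.

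\medskip

\noindent Proof of proposition \ref{prop; four}:
Extension by the identity over $h_i$ gives maps
$$p_i:\Diff_\partial(W_{J\cup\{i\}})\longrightarrow\Diff_\partial(W_J),\qquad i\notin J.$$
They make $I\mapsto\Diff_\partial(W_I)$ into a $4$-cube. Let ${\cal T}$ be its total homotopy fiber.

\medskip

\noindent Step One: $\pi_1{\cal T}=0$. For $J\subset\{1,2,3\}$, isotopy extension identifies the homotopy fiber of $p_4$ with $\Omega\Emb_\partial(h_4,W_J)$, naturally in $J$. So ${\cal T}$ is the loop space of the total homotopy fiber of the $3$-cube $J\mapsto\Emb_\partial(h_4,W_J)$. Apply the theorem of [GK] with $n=4$, $r=3$ and $p=q_j=1$. This cube is $3$-cartesian, so its total homotopy fiber is $2$-connected.

\medskip

\noindent Step Two: The group $\pi_1{\cal T}$ is the intersection of the kernels of $p_1,\dots,p_4$ on $\pi_1\Diff_\partial(W)$. Indeed, pushing the boundary inward across the $i$-th half-ball embeds $W_J$ in $W_{J\cup\{i\}}$. This defines a map $s_i$ of diffeomorphism groups with $p_is_i$ homotopic to the identity. The half-balls are disjoint, so $s_i$ commutes with $p_j$ for $j\neq i$. Form ${\cal T}$ by taking homotopy fibers in one direction at a time. At each stage the $s_i$ split the long exact sequence, so the homotopy groups of the new fiber are the kernels of $p_i$.

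\medskip

\noindent Step Three: The alternating sum lies in each kernel. After $h_i$ is filled in, $F_i$ bounds a $3$-ball whose interior misses $S$, the other spheres and the tubes. Hence, for $i\notin I$, the spheres $S_{I\cup\{i\}}$ and $S_I$ become isotopic, and their terms cancel. $\Box$

\subsection{\bf The Twists as Loops of Homeomorphisms}\label{subsection; top}

In this sub-section $X$ may be any closed simply connected topological four-manifold. We use the following theorems.

\medskip

\noindent I. Such manifolds are classified by the intersection form and the Kirby-Siebenmann invariant, and all isometries are realized by homeomorphisms [Fr], [FQ]. In particular, an orthogonal splitting of $H_2(X)$ with one summand a hyperbolic plane is induced by a homeomorphism $X\cong X'\sharp(S^2\times S^2)$.

\medskip

\noindent II. A primitive ordinary class is represented by a locally flat sphere with simply connected complement [LW], [FQ, Section 10.5].

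\medskip

\noindent III. Two homologous locally flat spheres with simply connected complements are ambient isotopic [Bo], [Su].

\medskip

\noindent IV. A locally flat surface has a normal bundle, unique up to ambient isotopy [FQ, Section 9.3].

\medskip

\noindent V. An element of $\Homeo(X,D)$ which acts trivially on homology is isotopic to the identity relative to $D$ [Q], [GGHKP], [OP].

\medskip

Call an oriented locally flat $(-2)$-sphere in $X-D$ {\em simple} if its complement in $X$ is simply connected. By IV it has a neighborhood $\phi:N\to X-D$, the unit disc bundle of a normal bundle. Transporting $\tau$ by $\phi$ gives a loop in $\Homeo(X,D)$.

\begin{lemm}\label{lemm; class}
For a simple sphere, the class of this loop in $\pi_1\Homeo(X,D)$ depends only on the homology class $\delta$ of the sphere. We denote it by $t(\delta)$.
\end{lemm}

\noindent Proof of lemma \ref{lemm; class}:
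Let $\phi,\phi'$ be such neighborhoods of two homologous simple spheres. By III and IV there is a homeomorphism $h$ of $X$, isotopic to the identity, such that $\phi'^{-1}h\phi$ is a bundle automorphism of $N$. It preserves the orientation of the zero section, because $\delta\neq-\delta$. The orientation preserving homeomorphisms of $S^2$ form a connected group, and so do the maps $S^2\to SO(2)$. After a further isotopy we may therefore assume $h\phi=\phi'$.

The balls $h(D)$ and $D$ lie in the connected manifold $X-\phi'(N)$. By the annulus theorem [FQ], an isotopy supported there makes $h$ the identity on $D$. The two loops are now conjugate by $h$. By V, $h$ lies in the identity component of $\Homeo(X,D)$, so they are homotopic. $\Box$

\begin{prop}\label{prop; top}
Let $\delta,F,G\in H_2(X,{\bf Z})$ satisfy (\ref{eq; triple}), with $\delta$ ordinary. Then every class $\delta+kF$ is represented by a simple sphere, and for all $k\in{\bf Z}$,
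$$\sum_{i=0}^4(-1)^i{4\choose i}\,t(\delta+(k+i)F)=0.$$
\end{prop}

\noindent Proof of proposition \ref{prop; top}:
The classes $F,G$ span a hyperbolic plane orthogonal to $\delta$. By I we can write $X\cong X'\sharp(S^2\times S^2)$ with $F=[S^2\times pt]$ and $\delta\in H_2(X')$. The class $\delta$ is primitive, and it is ordinary in $X'$. By II and IV it is represented by a sphere $\Sigma\subset X'$ with a disc bundle neighborhood $N'$ such that $X'-N'$ is simply connected.

Form the connected sum at a point of the interior of $N'$ not on $\Sigma$. Then $U=N'\sharp(S^2\times S^2)$ is a smooth manifold, topologically embedded in $X$, with simply connected complement. After an ambient isotopy $U$ misses $D$.

Inside $U$, tube $\Sigma$ to any finite number of parallel copies of $S^2\times pt$, with either orientation. The resulting sphere is simple. Indeed, the fundamental group of its complement is normally generated by a meridian, and a meridian can be pushed along a fiber of $N'$ into the simply connected set $X-U$.

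Let $\Sigma_k$ be such a sphere in the class $\delta+kF$. Take four more parallel copies of $S^2\times pt$ and join them to $\Sigma_k$ by arcs. A regular neighborhood of the union is a smooth copy of $W$ in $U$. In it, $S_I$ is a simple sphere in the class $\delta+(k+|I|)F$. Extend the null-homotopy of proposition \ref{prop; four} by the identity to $X$, and apply lemma \ref{lemm; class}. $\Box$

\medskip

\noindent Proof of main theorem \ref{main; exotic}(ii):
The smooth spheres $S_k$ are simple. By lemma \ref{lemm; class} the image of $\tau(S_k)$ in $\pi_1\Homeo(X,D)$ is $t(\delta+kF)$. So $\gamma_k$ maps to zero by proposition \ref{prop; top}. $\Box$

\begin{rem}
The order four cannot be lowered. By lemma \ref{lemm; cubic}, the third difference of $t(\delta+kF)$ has the nonzero cubic form $\pm 6(x\cdot F)^3$.
\end{rem}

\subsection{\bf The Twists after Stabilization}\label{subsection; stable}

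Two smooth theorems now replace I and III. Wall [Wall] proved that for indefinite $X$, every isometry of $H_2(X\sharp(S^2\times S^2))$ is realized by a diffeomorphism. By [AKMRS], two smooth spheres in a simply connected four-manifold which represent the same ordinary class and have simply connected complements become smoothly isotopic after one connected sum with $S^2\times S^2$.

\medskip

\noindent Proof of main theorem \ref{main; exotic}(iii):
Let $X_1=X\sharp(S^2\times S^2)$ and $A=[S^2\times pt]$. Tube $S_0$ to parallel copies of $S^2\times pt$ as in the previous proof. This gives a smooth copy of $W$ in $X_1$, in which $S_I$ has simply connected complement in $X_1$ and represents $\delta+(k+|I|)A$.

There is an isometry which exchanges the new hyperbolic plane with the span of $F$ and $G$, sends $A$ to $F$, and fixes the orthogonal complement of the two planes. It fixes $\delta$. Realize it by a diffeomorphism $g$ of $X_1$. Then $g(S_I)$ is homologous to $S_{k+|I|}$, and this class is ordinary.

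Form a second connected sum away from $g(W)$ and from $S_k,\dots,S_{k+4}$. There $g(S_I)$ is isotopic to $S_{k+|I|}$. Hence $\gamma_k=\sum_I(-1)^{|I|}\tau(g(S_I))$, which is zero by proposition \ref{prop; four}. $\Box$

\section{The Cubic Form as a Complete Rational Invariant}\label{section; cubic}

Let $L$ be an even unimodular lattice containing three orthogonal hyperbolic planes $H_1,H_2,H_3$. Let $F_i,F_i'$ be a standard basis of $H_i$, and let $\Delta\subset L$ be the set of roots. A {\em null line} in $\Delta$ is a set $\delta+{\bf Z}u$, where $\delta\in\Delta$ and $u$ is a primitive vector with $u^2=u\cdot\delta=0$. A function $f:\Delta\to{\bf Q}$ is {\em weakly cubic} if it is a polynomial of degree at most three along every null line.

The next proposition is an integral analogue, for one quadric, of the extension theorems of Kazhdan and Ziegler for weakly polynomial functions [KZ]. The proof is direct.

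\begin{prop}\label{prop; weak}
An odd weakly cubic function on $\Delta$ is the restriction of a cubic form on $L\otimes{\bf Q}$.
\end{prop}

We need two lemmas. In the first, a line is called isotropic if its direction is.

\begin{lemm}\label{lemm; poly}
Let $q$ be a nondegenerate quadratic form in at least three variables. If a polynomial $g$ has degree at most $d$ on every complex isotropic affine line, then $g=\sum_{i=0}^d q^ih_i$ with $\deg h_i\leq d-i$.
\end{lemm}

\noindent Proof of lemma \ref{lemm; poly}:
Restricting to isotropic lines through the origin shows that the homogeneous parts of $g$ of degree greater than $d$ vanish on the null cone. As $q$ is irreducible, $g=h_0+qg'$ with $\deg h_0\leq d$. On a generic isotropic line $q$ has degree exactly one. So $g'$ has degree at most $d-1$ on generic isotropic lines, and hence on all of them. If $d=0$ this means $g'=0$. Otherwise use induction on $d$. $\Box$

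\medskip

For $\delta\in L$ write $b_i=\delta\cdot F_i$.

\begin{lemm}\label{lemm; line}
Let $\delta\in\Delta$ and $\epsilon\in{\bf Z}$. Suppose that $b_2\neq\epsilon b_1$ or that $b_1=b_2=0$. Then there is a null line $\delta+{\bf Z}u$ with $u\cdot F_1=1$ and $u\cdot F_2=\epsilon$.
\end{lemm}

\noindent Proof of lemma \ref{lemm; line}:
Let $L_2=(H_1\oplus H_2)^\perp$, and write $\delta=a_1F_1+b_1F_1'+a_2F_2+b_2F_2'+v$ with $v\in L_2$. For $y\in{\bf Z}$ and $w\in L_2$ the vector
$$u=F_1'+\epsilon F_2'-(\epsilon y+w^2/2)F_1+yF_2+w$$
is primitive and isotropic, and it has the required products with $F_1$ and $F_2$. Put $m=b_2-\epsilon b_1$ and $\Psi(w)=b_1w^2/2-w\cdot v$. Then
$$u\cdot\delta=a_1+\epsilon a_2+ym-\Psi(w).$$
So it suffices to show that $\Psi:L_2\to{\bf Z}/m$ is onto.

If $b_1=b_2=0$, then $v$ is a root. It is primitive, and $\Psi$ is onto ${\bf Z}$. Otherwise $m\neq 0$, and by the Chinese remainder theorem we may work modulo a power of a prime $p$ dividing $m$.

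Suppose $p\nmid b_1$. We have
$$\Psi(sF_3+s'F_3')=s'(b_1s-v\cdot F_3')-s\,(v\cdot F_3).$$
Choose $s$ so that the coefficient of $s'$ is prime to $p$, and solve for $s'$.

Suppose $p\mid b_1$. Then $p\mid b_2$, and the equation $a_1b_1+a_2b_2+v^2/2=-1$ shows that $v\notin pL_2$. Choose $w_0\in L_2$ with $w_0\cdot v$ prime to $p$. Modulo $p$ the polynomial $s\mapsto\Psi(sw_0)$ is linear with nonzero slope. By Hensel's lemma it is onto modulo every power of $p$. $\Box$

\medskip

\noindent Proof of proposition \ref{prop; weak}:
Let $f$ be odd and weakly cubic. We subtract cubic forms from $f$ until it vanishes.

\medskip

\noindent Step One: We make $f$ vanish where $b_1=\pm 1$. The roots with $b_1=1$ are
$$\delta(v)=F_1'+v-(1+v^2/2)F_1,\qquad v\in H_1^\perp.$$
For primitive isotropic $u\in H_1^\perp$ we have $\delta(v+ku)=\delta(v)+k\,(u-(u\cdot v)F_1)$, which is a null line. So $g(v)=f(\delta(v))$ has degree at most three in each such direction $u$.

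The lattice $H_1^\perp$ has a basis of isotropic vectors. It consists of $F_2$, $F_2'$ and the vectors $F_2'+w-(w^2/2)F_2$, where $w$ runs over a basis of $L_2$. Hence $g$ is a polynomial. Rational points are Zariski dense in the null cone, so lemma \ref{lemm; poly} applies to $g$ with $d=3$.

Since $v^2=-2-2\,\delta(v)\cdot F_1'$, it follows that $g$ is the restriction of a polynomial of degree at most three in $\delta(v)$. Homogenize this polynomial with $b_1$ and subtract it from $f$. Now $f=0$ where $b_1=1$, and by oddness also where $b_1=-1$.

\medskip

\noindent Step Two: We make $f$ vanish also where $b_2=\pm 1$. In the same way, the restriction of $f$ to the roots with $b_2=1$ is a polynomial $g$ on $H_2^\perp$, of degree at most three on isotropic lines. It vanishes at the lattice points of the hyperplanes $b_1=\pm 1$, so $g=(b_1^2-1)g'$.

The function $b_1$ is nonconstant on a generic isotropic line. Therefore $g'$ has degree at most one on isotropic lines. By lemma \ref{lemm; poly} and homogenization with $b_2$, it is the restriction of a linear form $\ell$ on $L\otimes{\bf Q}$. Subtract from $f$ the cubic form $(b_1^2+\delta^2/2)\,\ell(\delta)$, which equals $(b_1^2-1)\ell$ on $\Delta$. Now $f=0$ whenever $b_1=\pm 1$ or $b_2=\pm 1$.

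\medskip

\noindent Step Three: We show that $f=0$. First let $\delta$ satisfy $|b_1-b_2|\notin\{0,2\}$. Apply lemma \ref{lemm; line} with $\epsilon=1$. Then $f(\delta+ku)$ vanishes at the four distinct values $k=-b_1\pm 1$, $-b_2\pm 1$. It has degree at most three, so $f(\delta)=0$.

For an arbitrary root, apply lemma \ref{lemm; line} with $\epsilon=0$ if $b_2\neq 0$, and with $\epsilon=2$ if $b_2=0$. Along this line $b_1-b_2$ changes by $\pm 1$ at each step. So all but three of its points are of the kind just treated, and $f$ vanishes on the whole line. $\Box$

\medskip

\noindent Proof of main theorem \ref{main; cubic}:
If the loop has finite order, its cubic form vanishes. By lemma \ref{lemm; cubic} this form is $\sum n_i(x\cdot\delta_i)^3$.

For the converse, take $L=H_2(X,{\bf Z})$. It is even with $b^\pm_2\geq 3$, so it contains three orthogonal hyperbolic planes. Every root is primitive and ordinary. By II and lemma \ref{lemm; class}, $t$ is defined on all of $\Delta$, and it is odd by (\ref{eq; odd}).

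Consider a null line $\delta+{\bf Z}u$. The vectors $\delta$ and $u$ are independent modulo every prime $p$. Indeed $u$ is primitive, and an equation $\delta=yu+pw$ would give
$$-1=\delta^2/2=py\,(u\cdot w)+p^2w^2/2\equiv 0\pmod p.$$
By unimodularity there is a class $G$ with $G\cdot u=1$ and $G\cdot\delta=0$, and $G^2$ is even. So proposition \ref{prop; top} applies with $F=u$.

It follows that for every homomorphism $\lambda:\pi_1\Homeo(X,D)\to{\bf Q}$, the function $\lambda\circ t$ is odd and weakly cubic. By proposition \ref{prop; weak} it is a cubic form. Hence $\lambda(\sum n_it(\delta_i))$ is a linear function of $\sum n_i\delta_i^3\in{\rm Sym}^3(L\otimes{\bf Q})$. The hypothesis says that this tensor is zero. So all $\lambda$ vanish on $\sum n_it(\delta_i)$, which therefore has finite order.

Finally let $X$ be the $K3$ surface. The diffeomorphism group acts transitively on the roots [FM], so every root is represented by a smooth simple sphere. The twists span a group of infinite rank in $\pi_1\Diff(X)$ by main theorem \ref{main; exotic}. In $\pi_1\Homeo(X,D)$ their rank is the dimension of the span of the tensors $\delta^3$.

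These tensors span ${\rm Sym}^3(L\otimes{\bf Q})$. To see this, let $P$ be a cubic form which vanishes on $\Delta$. Each primitive isotropic $u$ is the direction of a null line, and the leading coefficient of $P$ on that line is $P(u)$. So $P$ vanishes on the null cone, and $P(x)=x^2\ell(x)$ with $\ell$ linear. Then $\ell$ vanishes on the roots, which span $L\otimes{\bf Q}$, so $P=0$. The rank is thus ${24\choose 3}=2024$. $\Box$

\begin{rem}
Without the fixed ball our answer is slightly less precise. If ${\cal X}_\gamma$ is a trivial bundle, then $\tilde x$ differs from the pull-back of $x$ by a multiple $\ell(x)$ of the class of the base, and $C_\gamma(x)=3x^2\ell(x)$. So the twists generate a subgroup of $\pi_1\Homeo(K3)$ of rank at least $2002$ and at most $2024$. We have not determined the exact value. We also make no claim about the finite generation of the whole group $\pi_1\Homeo(K3)$, or about exotic elements of $\pi_0\Diff(K3)$.
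\end{rem}

\end{document}
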